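\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Strichartz estimates without Ikawa's conditions]{Strichartz estimates without loss outside convex obstacles, without Ikawa's conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the global Euclidean Strichartz estimates for the Schr\"odinger and wave equations outside any finite family of strictly convex obstacles in $\R^3$ such that no trapped ray is tangent to the boundary. Nothing is assumed on the size of the trapped set or on its expansion rates, and the obstacles may shadow each other. The main step is a smoothing estimate with arbitrarily small loss.
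\end{abstract}
\maketitle

\section{Introduction}

Let $(\Theta_i)$ be a finite family of disjoint compact convex bodies in $\R^3$, with smooth boundaries of positive curvature. Let $\Delta_D$ be the Dirichlet Laplacian in $\Omega=\R^3\setminus\bigcup\Theta_i$. We study the equations
\begin{align*}
i\partial_tu-\Delta_Du&=0, & u(0)&=u_0, &&\text{(Schr\"odinger)}\\
\partial_t^2u-\Delta_Du&=0, & (u,\partial_tu)(0)&=(u_0,u_1), &&\text{(Waves)}
\end{align*}
and ask whether they satisfy the same \emph{Strichartz estimates} as in $\R^3$ \cite{KT}.

For one obstacle, this was proved by Smith and Sogge \cite{SS95,SS00} for waves and by Ivanovici \cite{Iva} for the Schr\"odinger equation. Several obstacles trap rays, and the local smoothing estimate then has a loss \cite{Bur}. Burq, Guillarmou and Hassell \cite{BGH} discovered, on manifolds without boundary, that the Strichartz estimates can survive this loss if the trapped set is hyperbolic and thin. Lafontaine proved this for two obstacles \cite{Laf1,Laf2}, and then for finitely many \cite{Laf} under the two conditions of Ikawa \cite{Ika}:
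\begin{gather}
\sum_\gamma\lambda_\gamma d_\gamma e^{\alpha d_\gamma}<\infty\quad\text{for some }\alpha>0,\label{IK1}\\
\operatorname{Conv}(\Theta_i\cup\Theta_j)\cap\Theta_k=\emptyset\quad\text{for distinct }i,j,k.\label{IK2}
\end{gather}
In the pressure condition \eqref{IK1}, $\gamma$ runs over the primitive periodic rays, $d_\gamma$ is the length, and $\lambda_\gamma^2$ is the stable Jacobian.

The pressure condition is used twice in these works, for smoothing and for dispersion in logarithmic times. In dimension two, the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD} gives spectral gaps without it; see Vacossin \cite{Vac} for planar obstacles. Huang, Sogge, Tao and Zhang \cite{HSTZ} replaced dispersion by bilinear estimates, and proved lossless Strichartz estimates on negatively curved, even asymptotically hyperbolic surfaces. In higher dimensions the uncertainty principle fails for sets containing orthogonal lines, as studied by Cohen \cite{Coh1,Coh2}; see also \cite{JZZ} for anisotropic baker's maps. The billiard map in $\R^3$ is not conformal, so its trapped set may look like a union of lines at small scales.

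We remove \eqref{IK1} entirely, and keep only the following consequence of \eqref{IK2}, which appears in \cite{DSW}.

\begin{defn}[Non-grazing condition]
No ray that stays bounded in both directions of time is tangent to $\partial\Omega$.
\end{defn}

For example, any family of disjoint balls with aligned centres is non-grazing.

\begin{thm}\label{main}
Assume the non-grazing condition. Let
\begin{gather*}
\frac2q+\frac3r=\frac32,\quad q>2,\qquad\text{(Schr\"odinger)}\\
\frac1q+\frac3r=\frac32-s,\quad\frac1q+\frac1r\le\frac12,\quad q,r<\infty.\qquad\text{(Waves)}
\end{gather*}
Then, with Sobolev spaces defined by $\Delta_D$,
\begin{gather*}
\|u\|_{L^q(\R,L^r(\Omega))}\lesssim\|u_0\|_{L^2},\qquad\text{(Schr\"odinger)}\\
\|u\|_{L^q(\R,L^r(\Omega))}\lesssim\|u_0\|_{\dot H^s}+\|u_1\|_{\dot H^{s-1}}.\qquad\text{(Waves)}
\end{gather*}
\end{thm}

Most of the work goes into the following estimate.

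\begin{thm}\label{smooth}
Assume the non-grazing condition. For all $\chi\in C_c^\infty(\R^3)$ and $\varepsilon>0$,
\[
\|\chi e^{-it\Delta_D}u_0\|_{L^2(\R,H^{1/2-\varepsilon})}\lesssim\|u_0\|_{L^2}.
\]
\end{thm}

We do not treat grazing trapped rays, the endpoint $q=2$, or dimensions above three, and we do not show that the loss in Theorem \ref{smooth} is logarithmic.

\subsection*{Overview of the proof}
Section 2 reduces the problem to a quantization $M$ of the billiard map. Section 3 describes the trapped set at small scales. In Section 4 we show that a long-lived state can only sit where this set does look like a pair of orthogonal families of lines. As in \cite{BD}, the mechanism is unique continuation. In Section 5 we follow the direction of these lines along the dynamics and reach a contradiction. This gives $\|(1-M)^{-1}\|\lesssim h^{-\varepsilon}$. Finally, only wave packets can saturate a Strichartz estimate, and a wave packet escapes in logarithmic time up to a power of $h$. This power absorbs the loss $h^{-\varepsilon}$ (Sections 6 and 7). The idea of using bilinear estimates at this stage comes from \cite{HSTZ}.

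\subsection*{Notations}
\begin{itemize}
\item $h$ is the semiclassical parameter and $L=|\log h|$. Positive constants $c,C$ may change from line to line.
\item $\mathcal B=\Omega\cap\{|x|<2R_0\}$ and $\mathcal C=\{R_0<|x|<4R_0\}$, with $R_0$ large.
\item $\D$ is the unit disc. An ellipse $E$, of area $|E|$, is identified with an affine map from $\D$ onto it.
\item In Sections 3--5, small parameters are chosen in the order $\varepsilon\gg\sigma\gg\delta_0\gg\gamma\gg\eta$, and $r$ denotes a length.
\end{itemize}

\section{Reduction to the billiard map}

\subsection{The trapped set}
By compactness, the reflections of trapped rays are uniformly transversal. Hence the next obstacle hit is a locally constant function on the trapped set.

\begin{lem}
A trapped ray is determined by the sequence of obstacles that it hits.
\end{lem}

\begin{proof}
Take two rays with the same sequence, with reflection points $x_j,y_j$ and outgoing directions $u_j,v_j$. The numbers $(x_j-y_j)\cdot(u_{j-1}-v_{j-1})$ and $(x_j-y_j)\cdot(u_j-v_j)$, listed in order, form a bounded sequence. A flight adds a positive multiple of $1-u_j\cdot v_j$, and a reflection adds at least $c|x_j-y_j|^2$. So $x_j-y_j\to0$ as $j\to\pm\infty$. The sequence is monotone and tends to $0$ at both ends, whence $x_j=y_j$.
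\end{proof}

We can therefore split the oriented free segments of trapped rays into finitely many open and closed classes $a$ of small diameter. Choose a plane $P_a$ cutting the segments of class $a$ almost orthogonally near their middle. Nearby oriented lines are points of $T^*P_a$. The billiard map becomes a symplectic map $\kappa$, defined near a compact \emph{totally disconnected} set $K\subset\bigsqcup T^*P_a$.

The set $K$ is locally maximal and hyperbolic (see \cite{DSW}). Its local stable and unstable manifolds will be called \emph{leaves}. They are Lagrangian and uniformly smooth, and their tangent spaces are H\"older continuous, with some exponent $\alpha_0$. They correspond to concave and convex wave fronts of bounded curvature. In particular,
\begin{equation}\label{transv}
\text{the lines through a point $z$ near the free segment are transversal to all leaves.}
\end{equation}

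For $p\in K$ we fix uniformly smooth symplectic coordinates $(x,\xi)$ in which the unstable and stable leaves of $p$ are $\{\xi=0\}$ and $\{x=0\}$. Let $U_p$ be a unitary operator quantizing this chart. Along an orbit in $K$, the map reads
\begin{equation}\label{gen}
x_j=\partial_\xi S_j(x_{j+1},\xi_j),\quad\xi_{j+1}=\partial_xS_j(x_{j+1},\xi_j),\qquad S_j(x,0)=S_j(0,\xi)=0.
\end{equation}
For $n\in\mathbb Z$, write $d\kappa^n(p)=\operatorname{diag}(A_n,A_n^{-T})$ and $J_n=|\det A_n|$. We normalize the charts so that $A_1$ expands all vectors by more than some $\Lambda>1$. As these matrices are $2\times2$,
\begin{equation}\label{2d}
\|A_n^{-1}\|=\|A_n\|/J_n\le\Lambda^{-n},\qquad n\ge0.
\end{equation}
Every statement below has a \emph{mirror} version, which exchanges $\kappa$ and $\kappa^{-1}$, and $x$ and $\xi$.

\subsection{The quantized map}
Let $g=(g_a)\in\bigoplus L^2(P_a)$. In coordinates where $P_a=\{x_3=0\}$, define the free wave
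\[
\cW_ag(x)=\frac1{2\pi h}\int e^{\frac ih(x'\cdot\zeta+x_3\sqrt{1-|\zeta|^2})}\frac{\tilde\chi(\zeta)}{(1-|\zeta|^2)^{1/4}}\mathcal F_hg_a(\zeta)\,d\zeta,
\]
where $\tilde\chi\in C_c^\infty(\{|\zeta|<1\})$ equals $1$ for $|\zeta|\le1/2$. The following is a variant of the reduction to open quantum maps in \cite{NSZ}.

\begin{prop}\label{red}
There are a Fourier integral operator $M$ associated with $\kappa$, with $\|M\|\le1$ and microsupport close to $K$, an integer $n_*$, and cutoffs $\chi_a,\chi_a'$ supported close to the segments of class $a$, with the following property. Let $(h^2\Delta+1)v=0$ in $\Omega$, $v|_{\partial\Omega}=0$, and $\cN=\|v\|_{L^2(\mathcal C)}$. There is $g$, depending linearly on $v$, such that, up to errors $O(h^\infty)(\cN+\|g\|)$:
\begin{enumerate}
\item $k:=g-Mg=k_1+k_2$, with $\|k_1\|+\|k_2\|\lesssim\cN$ and $M^{n_*}k_1=M^{*n_*}k_2=0$;
\item $v^\sharp:=\sum_a(\chi_a\cW_ag-\chi_a'\cW_ak)$ vanishes on $\partial\Omega$, and $v^\flat=v-v^\sharp$ satisfies
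\[
(h^2\Delta+1)v^\flat=\sum_a[h^2\Delta,\chi_a']\cW_ak,\qquad\|v^\flat\|_{L^2(\mathcal B)}\lesssim\cN.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By geometric optics, the transversal reflection of free waves with data $f$ microlocalized near $K$ consists of free waves with data $M_0f$. Here $M_0$ is a Fourier integral operator associated with $\kappa$. It is microlocally unitary, because the flux of $\cW_af$ through $P_a$ is $\|f_a\|^2$. Let $M$ be $M_0$ composed with a cutoff equal to $1$ near $K$, normalized so that $\|M\|\le1$.

Microlocally near the points where the rays of class $a$ cross $P_a$, we have $v=\cW_af$ for some $f$. Propagation and reflection give $M_0f=f$ near $K$. Put $g=Bf$, where $B$ is a pseudodifferential cutoff equal to $1$ near $K$, with smaller support. Then $k=(B-M_0BM_0^{-1})f$, and this operator is microsupported on rays that are not trapped. These rays reach $\mathcal C$. The propagation theorem of Melrose and Sj\"ostrand \cite{MS} gives $\|k\|\lesssim\cN+O(h^\infty)\|v\|_{L^2(\mathcal B)}$. We split $k$ according to the direction of escape.

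Take $\chi_a=1$ near the segments of class $a$. Take $\chi_a'=\chi_a$ near their initial points and $\chi_a'=0$ after their first quarter. On the boundary, $v^\sharp$ is then the sum of an incident wave and its reflection. The equation for $v^\flat$ follows, since the beams leave $\{\chi_a=1\}$ inside the obstacles. Moreover $v^\flat=v$ in $\mathcal C$, and $v^\flat$ vanishes microlocally at the crossing points of the trapped rays. Every ray meets one of these two regions, so propagation gives the bound on $v^\flat$. In particular $\|v\|_{L^2(\mathcal B)}\lesssim\cN+\|g\|$, which controls the errors.
\end{proof}

\subsection{Logarithmic times}
We use the iterated WKB construction of Nonnenmacher and Zworski \cite[Sections 4 and 5]{NZ}.

\begin{lem}\label{wkb}
For $n\le CL$ we have $M^n=\sum_wM_w+O(h^\infty)$, where $w$ runs over at most $C^n$ itineraries. In the charts at the two ends of an orbit of $K$ with itinerary $w$,
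\[
M_wf(x)=\frac1{2\pi h}\int e^{iS_w(x,\xi)/h}\alpha_w(x,\xi)\mathcal F_hf(\xi)\,d\xi.
\]
Here $S_w$ generates $\kappa^n$, and $S_w$ and $\alpha_w$ are $O(e^{-cn})$ in $C^\infty$.
\end{lem}

\begin{proof}
Split $K$ into small open and closed pieces with disjoint neighbourhoods, and insert the corresponding cutoffs between the factors of $M^n$. By shadowing, each itinerary that contributes is followed by an orbit of $K$. The equations \eqref{gen} determine the orbit segment from $(x_n,\xi_0)$ by a contraction in $\ell^\infty$. So each $(x_j,\xi_j)$ is a function of $(x_n,\xi_0)$ with derivatives bounded independently of $n$. Since $x_0$ and $\xi_n$ are $O(\Lambda^{-n})$, the bound on $S_w$ follows by interpolation. Apply stationary phase at each step, with $\xi_0$ as a parameter. The term of order $h^k$ of the amplitude has derivatives of order $j$ bounded by $C_{jk}(1+n)^{C(j+k)}J_n^{-1/2}$.
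\end{proof}

Let $e_\rho$ be the normalized Gaussian coherent state at $\rho$. The lemma has two consequences.
\begin{itemize}
\item[(W1)] Let $n=\lceil CL\rceil$, with $C$ large. Modulo $O(h^\infty)\|g\|$, $M^ng$ is a superposition, of total weight $O(h^{-C'})\|g\|$, of Lagrangian states on unstable leaves with uniformly smooth amplitudes. The same holds for $M^{*n}g$ and stable leaves.
\item[(W2)] For $n\le CL$, $\langle M^ne_\rho,e_{\rho'}\rangle=O(h^\infty)$ unless an orbit of length $n$ joins the $h^{1/2-\eta}$-neighbourhoods of $\rho$ and $\rho'$.
\end{itemize}

\section{The trapped set at small scales}

\subsection{Escape times}
In the chart at $p$, put
\[
X_p=\{x:(x,0)\in K\},\qquad Y_p=\{\xi:(0,\xi)\in K\},\qquad F_n(x)=\kappa^n(x,0).
\]
Following an idea of Yomdin \cite{Yom}, we measure sizes with many derivatives. Fix a large integer $\nu$. For an ellipse $E$ meeting $X_p$, let
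\[
|F_n|_E=\max_{1\le j\le\nu}\sup_\D\|D^j(F_n\circ E)\|.
\]
Let $T(E)$ be the first $n$ at which $|F_n|_E$ exceeds a small constant depending on $\nu$. It can only increase when $E$ shrinks. In the charts along a point of $E\cap X_p$, each step multiplies all these derivatives by the linearized map, up to an error that is small compared with $|F_n|_E$. By \eqref{2d},
\begin{equation}\label{growth}
e^{c(n'-n)}\lesssim\frac{|F_{n'}|_E}{|F_n|_E}\lesssim\Big(\frac{J_{n'}}{J_n}\Big)^{1-c_1},\qquad n\le n'\le T(E),
\end{equation}
with $c,c_1>0$ independent of $\nu$. The Jacobians are those of any point of $E$, by bounded distortion. If the axes of $E$ exceed $h^2$, then $T(E)\le CL$ for small $h$, with $C$ independent of $\nu$. The area of the final image is comparable to
\[
\mathcal A(E):=|E|J_{T(E)}\lesssim1.
\]

\begin{lem}\label{poly}
There is $N=N(\delta_0)$ with the following property. Let $E$ meet $X_p$ and have axes larger than $h^2$. If $\|D(F_j\circ E)\|\lesssim h^{\delta_0/2}$ on $\D$ for $j\le n$, then $F_n\circ E$ is within $O(h^{100})$, in $C^\infty(\D)$, of its Taylor polynomial of degree $N$.
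\end{lem}

\begin{proof}
Put $f_j=F_j\circ E$. Suppose that $\|D^kf_j\|\lesssim_kh^{\delta_0/4+ak}$ for all $k\ge1$ and some $a>0$, as is true for $j=0$. For $m\le c\delta_0L$ we have $\|D^i\kappa^m\|\lesssim_ih^{-i\delta_0/4}$. The chain rule gives $\|D^kf_{j+m}\|\lesssim h^{ak}$. Interpolation between the first derivative and a high one also gives $\|D^kf_{j+m}\|\lesssim h^{\delta_0/2}$. So the assumption holds at time $j+m$ with $a/2$. Only $O(1/\delta_0)$ such steps are needed.
\end{proof}

The next lemma excludes crosses from the level sets of these polynomials. It is akin to Furter's description of limits of coordinates of the plane \cite{Fur}.

\begin{lem}\label{cross}
Let $P_h=(\varphi_h,\psi_h)$ and $Q_h$ be polynomial maps of $\mathbb C^2$. Suppose that, locally uniformly, $Q_h\circ P_h\to\mathrm{id}$ and $\varphi_h$ tends to a polynomial $\varphi$. If $\varphi$ is constant on $\{x_2=0\}$, then it depends only on $x_2$.
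\end{lem}

\begin{proof}
Say $\varphi(x_1,0)=0$, and suppose that $\varphi$ has positive degree in $x_1$. Choose a circle $|x_2|=t$ on which the leading coefficient has no zero. For large $b$, the roots $x_1$ of $\varphi=b$ over this circle are simple, so they form a finite covering. Hence, for small $h$, the set $\{\varphi_h=b\}$ contains a closed curve $\Gamma_h$, bounded uniformly in $h$, along which $x_2$ has nonzero winding number.

Let $q_h=Q_h(b,\cdot)$. Then $\varphi\circ q_h=b+o(1)$ on the curve $\psi_h(\Gamma_h)$. By the maximum principle, this also holds on the bounded components of its complement. So the second component of $q_h$ has no zero there. This contradicts the argument principle.
\end{proof}

\subsection{Axes}
Let $h\le r\le h^{1/8}$ and let $D$ be the disc of centre $0$ and radius $r$. Let $n_0(p,r)$ be the first $n$ such that $r\sup_D\|DF_n\|\ge h^{\delta_0}$.

\begin{defn}
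A unit vector $V$ is an \emph{axis} of $(X_p,r)$ if
\[
\sup_D|DF_{n_0}V|\le h^\gamma\sup_D\|DF_{n_0}\|.
\]
Axes of $(Y_p,r)$ are given by the mirror definition.
\end{defn}

Two axes of $(X_p,r)$ agree up to sign and $O(h^\gamma)$. For any unit vector $V$ and any $n\in\mathbb Z$,
\begin{equation}\label{tri}
\|A_n\|\lesssim|A_nV|\sum_{j\text{ between }0\text{ and }n}\frac{J_j}{|A_jV|^2}.
\end{equation}
To see this, write each step as a triangular matrix in orthonormal bases starting with $A_jV/|A_jV|$, and multiply. The same proof applies to $DF_n(y)$ for $y\in D$.

\begin{lem}\label{weak}
If $V$ is an axis of $(X_p,r)$, there is $n>0$ such that $|A_nV|^2\le h^{\gamma/2}J_n$ and $r^2J_n\lesssim h^{2\delta_0}$.
\end{lem}

\begin{proof}
By Lemma \ref{poly}, $|DF_{n_0}(y)V|\lesssim h^\gamma\|DF_{n_0}(y)\|$ on a fixed proportion of $D$. For each such $y$, \eqref{tri} gives $n\le n_0$ with $|DF_n(y)V|^2\lesssim Lh^\gamma J_n$. One value of $n$ serves on a set of relative measure $\gtrsim1/L$. By Lemma \ref{poly} and the Remez inequality, the bound extends to $y=0$ at the cost of a power of $L$. The second inequality bounds the area of $F_n(D)$.
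\end{proof}

\subsection{Parallel leaves}
We say that $p$ has a \emph{forward loop} of length $\ell$ if, for some $n\ge0$,
\[
|\log J_n|=\ell L,\qquad\|A_n\|\le h^{-\sigma}J_n^{1/2}.
\]
A \emph{backward loop} is defined in the same way with $n\le0$. We will use that, for small $\sigma$,
\begin{equation}\label{sum}
\sum_{j\ge0}\min(C^jh^c,\Lambda^{-j}h^{-C\sigma})\lesssim h^{c'},\qquad c'>0\text{ independent of }\sigma.
\end{equation}

\begin{lem}\label{flat}
There is $c_0>0$ such that the following holds for small $\sigma$. Let $p$ have a forward loop of length $\ell$, let $0\le\mu\le\min(\ell,1-\ell)$, and put $\Xi=h^{(1-\mu)/2-6\sigma}$. If the stable leaves $x=s(\xi)$ and $x=s'(\xi)$ meet $\{|x|\le h^{1/2-6\sigma},|\xi|\le\Xi\}$, then
\[
\osc_{|\xi|\le\Xi}(s-s')\le h^{c_0}\Big(\inf_{|\xi|\le\Xi}|s-s'|+h^{(1+\mu)/2}\Big).
\]
\end{lem}

\begin{proof}
Put $r_0=h^{1/2-6\sigma}$ and $d=|s(\xi)-s'(\xi)|+h^{(1+\mu)/2}$. By Gronwall's lemma, used first with $s'=0$, it is enough to prove $\Xi\|D(s-s')(\xi)\|\lesssim h^cd$ when $|\xi|\le\Xi$ and $s(\xi),s'(\xi),s'(0)=O(r_0)$.

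We use charts along the orbit of $(s'(0),0)$. While this orbit is close to that of $p$, we obtain them from the charts of $p$ by the shear that straightens the stable leaf. Let $(x_j,\xi_j)$ be the orbit of $(s(\xi),\xi)$, stopped when $|x_j|$ reaches a small constant. By \eqref{2d}, both orbits stay within $O(r_0J_j\Lambda^{-j}+\Xi)$ of that of $p$ while this quantity is small, and then $|x_j|\lesssim dJ_j$. By \eqref{gen}, a vector tangent to the stable leaf satisfies
\[
\dot x_j=\tilde a_j\dot x_{j+1}+O(|x_j|)\dot\xi_j,\qquad\dot\xi_{j+1}=\hat a_j^T\dot\xi_j.
\]
The matrices $\tilde a_j,\hat a_j$ differ from $A_jA_{j+1}^{-1}$ by $O(r_0J_j\Lambda^{-j}+\Xi)$, and a product of $i$ consecutive ones is $O(\Lambda^{-i})$. Let $\beta_j$ be the larger of the norms of $\tilde a_0\cdots\tilde a_{j-1}$ and $\hat a_0\cdots\hat a_{j-1}$. Then
\[
\Xi\|D(s-s')(\xi)\|/d\lesssim\sum_jt_j,\qquad t_j:=\Xi\beta_j^2|x_j|/d.
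\]

Let $n$ be the end of the loop. For $j\le n$ we have $\|A_j\|\le h^{-\ell/2-\sigma}$, and telescoping gives
\[
\beta_j\lesssim\|A_j^{-1}\|+\Lambda^{-j}\sum_{i<j}(r_0\|A_i\|+\Xi)\lesssim\|A_j^{-1}\|+\Lambda^{-j}h^{\mu/2-C\sigma}.
\]
If the second term is the larger one, then $t_j\lesssim\Lambda^{-j}h^{-C\sigma}$, since $\Xi/d\le h^{-\mu-6\sigma}$. Otherwise $r_0J_j\Lambda^{-j}$ is small, so that
\[
t_j\lesssim\Xi\|A_j^{-1}\|^2J_j=\Xi\|A_j^{-1}\|\|A_j\|\lesssim\Lambda^{-j}h^{-C\sigma}.
\]
Also $t_j\lesssim C^j\Xi$. Thus $\sum_{j\le n}t_j\lesssim h^c$ by \eqref{sum}. Finally $\beta_n\lesssim h^{\mu/2-C\sigma}$, because $\mu\le\ell$. So $t_{n+i}\lesssim\min(C^it_n,\Lambda^{-i}h^{-C\sigma})$, and \eqref{sum} applies again.
\end{proof}

\section{An uncertainty principle}

Let $p,q\in K$ and $r,\tilde r\in[h^{4/5},h^{1/5}]$. Let $a,b$ be linear maps of $\R^2$ whose singular values are within a factor $h^{-9\eta}$ of $r$ and $\tilde r$ respectively. Put $\mathsf X=a^{-1}X_p$ and $\mathsf Y=b^{-1}Y_q$. In this section the Fourier transform is the classical one. We consider functions $f$ on $\R^2$ such that:
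\begin{itemize}
\item[(H1)] $\|f\|_\infty+\|\hat f\|_\infty\le h^{-C_0\sigma}$, for a fixed $C_0\ge1$;
\item[(H2)] outside the $h^{2\sigma}$-neighbourhoods of $\mathsf X$ and $\mathsf Y$ respectively, $f$ and $\hat f$ have norm at most $h^\varepsilon$ in $L^1\cap L^\infty$;
\item[(H3)] $|\langle f,e^{i\xi_0\cdot x-|x-x_0|^2/2}\rangle|\ge1$ for some $|x_0|,|\xi_0|\le h^{-9\eta}$.
\end{itemize}

\begin{prop}\label{up}
Given $\varepsilon$ and $C_0$, for every small $\sigma$ one can choose $\delta_0$ and $\gamma$ so that the following holds for small $\eta$ and $h$. If such an $f$ exists, then $(X_p,r)$ has an axis $V$, $(Y_q,\tilde r)$ has an axis $W$, and
\[
|a^{-1}V\cdot b^{-1}W|\le h^\gamma|a^{-1}V||b^{-1}W|.
\]
\end{prop}

It is enough to prove this along a subsequence of any sequence $h\to0$. We extract subsequences without further mention.

\subsection{Unique continuation}
The following lemma combines Beurling's gap theorem (see \cite{Koo}) with Holmgren's convexification. For $f\in\mathcal S'(\R^2)$, call a unit vector $e$ \emph{regular} if $\hat f=0$ on balls $B(R_je,cR_j)$, for some $c>0$ and $R_j\to\infty$.

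\begin{lem}\label{holm}
Let $x\in Z=\supp f$, let $D$ be a closed disc centred at $x$, and let $\Gamma$ be the component of $x$ in $Z\cap D$. There is no real polynomial $\psi$ such that $\nabla\psi(x)$ is regular and $\psi<\psi(x)$ on $\Gamma\setminus\{x\}$.
\end{lem}

\begin{proof}
Suppose there is one, with $\psi(x)=0$ and $\nabla\psi(x)=e$. Shrink $D$ so that $|\nabla\psi-e|<c/4$ on it. A component of a compact set is the intersection of its open and closed neighbourhoods. So there are $\delta>0$ and an open and closed subset $Z_0\supset\Gamma$ of $Z\cap D$ such that $Z_1=Z_0\cap\{\psi\ge-2\delta\}$ avoids $\partial D$.

Take $\chi=1$ near $Z_1$, supported inside $D$ and away from $Z\setminus Z_0$. Take cutoffs $\chi_m$ with the same properties, bounded in $C_c^\infty$, such that $|\partial^\alpha\chi_m|\le C(Cm)^{|\alpha|}$ for $|\alpha|\le m$ \cite[Sections 1.4 and 8.4]{Hor}. Fix a real polynomial $P$ and a small $t$, and put
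\[
G(z)=\langle\chi f,e^{-iz(\psi+tP)}\rangle,\qquad\operatorname{Im}z\ge0.
\]
Replacing $\chi$ by $\chi_m$ changes $G$ by $O(\langle z\rangle^Ce^{-\delta\operatorname{Im}z})$. Take $m$ to be a small multiple of $R_j$, and $|z-R_j|\le c'R_j$ with $c'$ smaller still. Then $m$ integrations by parts show that the new test function has exponentially small Fourier transform outside the gap of $\hat f$. Hence $|G(z)|\lesssim R_j^Ce^{-\delta\operatorname{Im}z}$ on these half discs.

Now $G$ is the Fourier--Laplace transform of a compactly supported distribution on $\R$. If it is nonzero and $\beta$ is the maximum of its support, then $R^{-1}\log|G(Rz)|\to\beta\operatorname{Im}z$ in $L^1_{\rm loc}$ of the upper half plane \cite[Chapter 16]{Hor}. So $\beta\le-\delta$. Thus $\langle\chi f,\theta(\psi+tP)\rangle=0$ for all $\theta\in C_c^\infty(-\delta,\infty)$. Differentiating at $t=0$, we see that $\theta'(\psi)\chi f$ annihilates all polynomials. Hence $f=0$ near $x$, a contradiction.
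\end{proof}

\subsection{Selection of an ellipse}
Assume (H1)--(H3). We work in the variable of $f$, and write $F_n,T(E),\mathcal A(E)$ for $F_n\circ a,T(aE),\mathcal A(aE)$. Let $E^*$ be the ellipse centred at $0\in\mathsf Y$ that is dual to $E$. Let $T^*(E)$ be the mirror escape time of $bE^*$.

\begin{lem}\label{select}
Let $0<\delta\le\sigma$ and $C_1\ge1$, and let $\nu$ be large in terms of them. Let $E_0$ be an ellipse centred at $0$, with
\[
B(0,h^{-11\eta})\subset E_0\subset B(0,h^{-\delta/(1000C_1)}).
\]
Let $\mathcal E$ be the family of ellipses $E\subset E_0$ that meet $\mathsf X$ and have $|E|\ge h^\delta$, or the subfamily of those homothetic to $E_0$. Suppose that $\Phi:\mathcal E\to\R$ satisfies
\begin{gather}
\Phi(E')\ge\Phi(E)-C_1\log(|E|/|E'|)-C\quad\text{for }E'\subset E,\label{lip}\\
\sup\Phi\le\Phi(E_0)+\delta L/4.\label{bdd}
\end{gather}
Then there are $E=E(h)\in\mathcal E$ and a unit vector $\omega$ such that, in coordinates where $E=\D$:
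\begin{enumerate}
\item $F_{T(E)}$ converges in $C^{\nu-1}$ to a map $F$. For each large integer $k$ there is a segment $I_k$, of direction $\omega$ and fixed length, such that $F$ is constant on $I_k$ but not near any of its points.
\item If $\mathcal E$ is the full family, there is an ellipse $E_k$ containing the midpoint of $I_k$, with semi-axes $k^{-1/\nu}$ along $\omega$ and $k^{-1}$ across, such that $\Phi(E_k)\le\Phi(E)+\frac34\log k$ for small $h$.
\item The mirror maps on the dilates $RE^*$, taken at their escape times and rescaled to $\D$, have a limit $\Psi$ as $h\to0$ and then $R\to\infty$ along a sequence. It has a nonconstant Taylor term at $0$, and the first such term vanishes at $\omega^\perp$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Tempered ellipses.} Fix a radial $\theta\in C_c^\infty(\frac12\D)$ of integral $1$, and put $m(E)=|\int\theta\cdot f\circ E|$. Let $\tau$ be very large, depending on all the other parameters. Call $E$ \emph{tempered} if
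\[
m(E(z+\rho\D))\le2\rho^{-\tau}(1+|z|)^{\tau^2}m(E)\qquad\text{for }z\in\R^2,\ 0<\rho\le1.
\]
Every $E'$ with $m(E')>0$ gives a tempered $E''=E'(z+\rho\D)$ with
\begin{equation}\label{temper}
m(E'')\ge\rho^{-\tau}(1+|z|)^{\tau^2}m(E'),
\end{equation}
by almost maximizing $\rho^\tau(1+|z|)^{-\tau^2}m(E'')$. If $m(E')\ge h^{100C_0\sigma}$, then (H1) shows that $\rho^{-1}$ and $1+|z|$ are at most $h^{-\eta/2}$.

Let $E=\D$ be tempered. By a dyadic decomposition in frequency, any Schwartz function is a rapidly convergent sum of convolutions with dilates of $\theta$. Therefore $f/m(E)$ is bounded in $\mathcal S'$. For the same reason, an ellipse $E'$ of centre $z$ and semi-axes in $[\rho,1]$ satisfies
\begin{equation}\label{temper2}
m(E')\lesssim\rho^{-\tau}(1+|z|)^{\tau^2}m(E).
\end{equation}

\emph{The maximizer.} Let $\beta=\delta/(100C_0\sigma)$. Choose $\alpha>0$, independent of $\nu$, with $\alpha|T-T^*|\le\delta L/100$ on $\mathcal E$. Let $E$ maximize, up to $1$, the quantity
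\[
\mathcal P(E)=\Phi(E)+\tfrac12\log|E|+\beta\log m(E)+\alpha\big(T(E)-T^*(E)\big)
\]
among the tempered $E\in\mathcal E$ with $m(E)\ge h^{100C_0\sigma}$. We take $200C_0\sigma<\varepsilon$, so that by (H2) this lower bound already forces $E$ to meet $\mathsf X$.

By (H3), some ellipse homothetic to $E_0$, of diameter $h^{10\eta}$ and centred in $B(0,h^{-10\eta})$, has $m\gtrsim1$. Indeed, convolution with the rescaled $\theta$ is invertible on the frequencies of the Gaussian. Tempering this ellipse gives a competitor with $\mathcal P\ge\Phi(E_0)-\delta L/20$. By \eqref{bdd} and (H1), it follows that
\[
|E|\ge h^{3\delta/4},\qquad m(E)\ge h^{50C_0\sigma}.
\]
So $E$ is far from both constraints. Pass to coordinates where $E=\D$. Then $f/m(E)$ converges to some $f_\infty\in\mathcal S'$, whose support $Z$ meets $\frac12\D$. Also $F_{T(E)}\to F$ in $C^{\nu-1}$. By (H2), $F(Z\cap\D)\subset K$. Hence $F$ is constant on connected subsets of $Z\cap\D$.

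\emph{Use of maximality.} Let $O\Subset\D$ be an open set meeting $Z$. Consider ellipses of a fixed orientation, with semi-axes $(k^{-1/\nu},k^{-1})$ or $(k^{-1},k^{-1})$. Since mollifications of $f_\infty$ converge to $f_\infty$, for each large $k$ there is such an ellipse $E_k$, centred in $O$, whose concentric copy $E'=k^{-2/\tau}E_k$ has $m(E')\ge cm(E)$ for small $h$. Here $c$ does not depend on $k$, and $E'$ meets $Z$.

Let $E''=E'(z+\rho\D)$ be the associated tempered ellipse. Comparing \eqref{temper} and \eqref{temper2} gives
\[
1+|z|\lesssim k^{(\tau+2)/\tau^2}(1+k^{-1/\nu}|z|).
\]
So $E''\subset E_k$, and $E''$ is a competitor. We write $\mathcal P(E'')\le\mathcal P(E)+1$ and apply \eqref{lip} to $E''\subset E_k$. The gain $\beta\tau|\log\rho|$ outweighs the loss due to $\rho$, and we obtain
\begin{multline}\label{key}
\Phi(E_k)-\Phi(E)+\alpha\big(T(E_k)-T(E)\big)+\alpha\big(T^*(E)-T^*(E_k)\big)\\
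\le\tfrac12\log(|E|/|E_k|)+\tfrac1{10}\log k+C.
\end{multline}
Both time differences are nonnegative. When $E_k$ is a disc, \eqref{lip} shows that they are at most $N_1\log k$, with $N_1=(2C_1+2)/\alpha$. We take $\nu\gg N_1$.

\emph{Regular directions.} Fix a large integer $k_0$. For infinitely many $R=k_0^j$, the escape times of $RE^*$ and $k_0^{-1}RE^*$ differ by at most $2N_1\log k_0$. For these $R$, the derivatives at $0$ of orders $1$ to $\nu-1$ of the final map on $RE^*$ are not all below $k_0^{-\nu}$. Otherwise \eqref{growth} would give a difference of at least $c\nu\log k_0-C$. So a limit $\Psi$ has a nonconstant Taylor term.

Let $e$ be a unit vector at which the first such term is nonzero. Then $\Psi$ is not constant on the ray of direction $e$. As $K$ is totally disconnected, $\Psi(te)\notin K$ for some $t\in(0,1)$. By (H2), $\hat f_\infty$ vanishes on the balls $B(Rte,cR)$. Thus $e$ is regular. In particular all but finitely many directions are regular.

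\emph{The segments.} Define the order of a point as the least $j\ge1$ with $D^jF\ne0$ there. Some point of $Z$ in the open disc has order at most $\nu/2$. Otherwise the discs $E_k$ would have $T(E_k)-T(E)\ge c\nu\log k-C$. Take a point $x_0\in Z$ of minimal order $j$, and let $u$ be a component of $D^{j-1}F$ with $du(x_0)\ne0$. Near $x_0$, connected subsets of $Z$ lie in level curves of $u$. This is clear if $j=1$, and if $j>1$ then $u=0$ on $Z$.

Let $x\in Z$ be close to $x_0$. We apply Lemma \ref{holm} with $\psi(y)=e\cdot y-C|y-x|^2$. If $Z$ did not contain an arc of the level curve on both sides of $x$, an open set of directions $e$ would be forbidden from being regular. So it does contain such an arc, and the normal at $x$ is not regular. By continuity this normal does not depend on $x$; call it $\omega^\perp$. Thus $Z$ is, near $x_0$, a union of parallel segments on which $F$ is constant and has order $j$. This proves (1) and (3). Finally, (2) is \eqref{key} for the thin ellipses, with $O$ close to $x_0$ and $I_k$ centred at a point of $Z\cap E_k$.
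\end{proof}

\subsection{Proof of Proposition \ref{up}}
We apply Lemma \ref{select} three times.

\subsection*{The final image is thin}
Take $E_0=B(0,h^{-11\eta})$, $\delta=\sigma$ and $\Phi=\frac2{c_1}\log\mathcal A$. Then \eqref{lip} holds with $C_1=2/c_1$. Suppose that \eqref{bdd} holds. Since $F$ is constant on $I_k$, we have $|F_{T(E)}|_{E_k}\lesssim1/k$ for small $h$. By \eqref{growth}, $\mathcal A(E_k)\gtrsim k^{c_1-1/\nu}\mathcal A(E)$. This contradicts (2) for large $k$. So \eqref{bdd} fails, and since $\mathcal A\lesssim1$,
\begin{equation}\label{thin}
\mathcal A(E_0)\lesssim h^{c_1\sigma/8}.
\end{equation}

\subsection*{Existence of the axes}
Choose $\delta_0\ll\sigma$, let $N$ be given by Lemma \ref{poly}, and let $\delta\ll\delta_0/N$. On $B(0,h^{-\delta})$, the maps $F_n$ with $n\le n_0=n_0(p,r)$ are polynomials up to $O(h^{100})$. This follows by induction on $n$, because the growth of polynomials keeps their size below $h^{\delta_0-2N\delta}$. Let $P=(\varphi,\psi)$ be the polynomial for $n_0$, read in the chart at $\kappa^{n_0}p$, with $\varphi$ the larger component.

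Let $E\subset B(0,h^{-\delta})$ have axes at least $h^{2\delta}$. Then $h^{2\delta_0}\le\osc_E\varphi\le h^{\delta_0/2}$. If $E$ meets $\mathsf X$, we get $n_0\le T(E)\le n_0+C\delta_0L$. Let $\varphi_E$ be $\varphi\circ E$, normalized to vanish at $0$ and to have oscillation $1$ on $\D$. By \eqref{thin}, $|\det DP|\lesssim h^{c_1\sigma/8}$. Since $\delta_0\ll\sigma$,
\begin{equation}\label{wedge}
d(F_{T(E)}\circ E)\wedge d\varphi_E\to0.
\end{equation}
On the unstable leaf, $\kappa^{-n_0}$ has bounded derivatives. A Taylor polynomial of this map gives a polynomial $Q$ of bounded degree with $Q\circ P=\mathrm{id}+O(h)$ on $B(0,h^{-\delta})$. So Lemma \ref{cross} applies to every limit of the $\varphi_E$.

Call a vector $v$ admissible for $E$ if $\osc_{[x,x+v]}\varphi\le\osc_E\varphi$ for some $x\in E$. Let $d(E)\ge1$ be the supremum of the lengths of admissible vectors, in coordinates where $E=\D$. We claim that
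\begin{equation}\label{long}
d(E_0)>h^{-\delta/(8N)}.
\end{equation}
If not, $\Phi=-2N\log d$ satisfies \eqref{bdd}, and \eqref{lip} with $C_1=2N$. Take $E$ from Lemma \ref{select}, with $\omega=(1,0)$, and let $\varphi_\infty=\lim\varphi_E$. If a level curve of $\varphi_\infty$ crossed $I_k$ transversally, then by \eqref{wedge} $F$ would be locally constant there. So $\varphi_\infty$ is constant on $I_k$. By Lemma \ref{cross} it depends only on $x_2$. In particular $d(E)\to\infty$ and $\osc_{E_k}\varphi_E\lesssim1/k$.

Let $v$ be admissible for $E_k$. Then $ck^{1/N}v$ is admissible for $E$, since $\varphi$ has degree at most $N$. Also $|v_2|\lesssim\max(1,|v|)/k$ for small $h$, since $\varphi_\infty$ is a nonconstant polynomial in $x_2$. Hence $d(E_k)\lesssim k^{1/\nu-1/N}d(E)+1$. This contradicts (2), and proves \eqref{long}.

Let $\omega_X$ be the direction of a segment realizing \eqref{long}. Let $E_1$ be $E_0$ stretched by $h^{-\delta/(16N)}$ along $\omega_X$. The limit of $\varphi_{E_1}$ is constant on a line of this direction, so it depends only on the transverse variable. Thus $\osc_{E_1}\varphi\lesssim\osc_{E_0}\varphi$, and therefore
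\begin{equation}\label{axis}
\sup_{E_0}|\omega_X\cdot\nabla\varphi|\lesssim h^{\delta/(16N)}\sup_{E_0}|\nabla\varphi|.
\end{equation}
The same bound holds for $\omega_X\cdot\nabla\psi$, by the estimate on $\det DP$. So $a\omega_X$ is the direction of an axis, if $\gamma\le\delta/(20N)$ and $\eta$ is small. The mirror argument, applied to $\hat f$, gives a direction $\omega_Y$.

\subsection*{Orthogonality}
Choose $\gamma\ll\delta'\ll\delta/N^2$, and suppose that $|\omega_X\cdot\omega_Y|>h^\gamma$. Let $E_0$ now be given by the linear map with columns $h^{-2\gamma}\omega_X$ and $h^{-2\gamma}\omega_Y^\perp$. Apply Lemma \ref{select} to the homothetic family, with $\delta'$ and $\Phi=0$. In the coordinates of $E$ and $E^*$, both $\omega_X$ and $\omega_Y$ become horizontal. By \eqref{wedge}, \eqref{axis} and their mirror versions, $F$ depends only on $x_2$, and $\Psi$ only on $\xi_2$. By (1), $\omega$ is horizontal. But the first Taylor term of $\Psi$ is then a multiple of a power of $\xi_2$, which does not vanish at $\omega^\perp$. This contradicts (3). \qed

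\section{Smoothing effect with arbitrarily small loss}

\begin{prop}\label{res}
For every $\varepsilon>0$ we have $\|g\|\lesssim h^{-\varepsilon}\|g-Mg\|$ for small $h$.
\end{prop}

Suppose on the contrary that $\|g\|=1$ and $\|g-Mg\|\le h^{10\varepsilon}$ along a sequence. Since $\|M\|\le1$, we have $\|g-M^*g\|\lesssim h^{5\varepsilon}$. So $M^ng$ and $M^{*n}g$ are within $h^{4\varepsilon}$ of $g$ for $n\le CL$. Let $g^u=M^ng$ and $g^s=M^{*n}g$, with $n$ as in (W1). Let $\mathcal Tg(\rho)=(2\pi h)^{-1}\langle g,e_\rho\rangle$, which is an isometry. A set is \emph{negligible} if the integral of $|\mathcal Tg|^2$ over it is $O(h^c)$ for some $c>0$. By (W1), the points at distance more than $h^{1/2-\eta}$ from $K$ form a negligible set.

\subsection{Local models}
Call $(p,\mu)$ \emph{admissible} if $\mu\in\eta\mathbb N$ and $p$ has a backward loop of length $\ell$ with $\mu\le\min(\ell,1-\ell)$. The pair $(p,0)$ is always admissible. Put $r=r_\mu=h^{(1-\mu)/2}$. For $y\in Y_p$ with $|y|\le h^{1/2-3\eta}$, write the unstable leaf of $(0,y)$ as $\xi=\nabla\phi_y(x)$, and set
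\[
\cR_yv(x)=r\,(e^{-i\phi_y/h}U_p^*v)(rx),\qquad\Pi_t=\chi(h^tx)\chi(h^tD_x),
\]
where $\chi\in C_c^\infty$ equals $1$ on a large ball.

By the mirror of Lemma \ref{flat}, the gradient of $(\phi_{y'}-\phi_y)(rx)/h$ is $d+O(h^{c_0}\langle d\rangle)$ for $|x|\le h^{-6\sigma}$, where $d=r(y'-y)/h$. Its higher derivatives obey the corresponding symbol bounds, by interpolation with the bound $r^j/h\le h^{j/4-1}$ for the derivatives of order $j$ of the phase. Thus, after applying $\cR_y$, the other leaves are horizontal for the purposes of nonstationary phase.

Fix a large absolute constant $C_2$. Call $y$ \emph{heavy} if
\[
\|\Pi_{4\eta}\cR_yg\|>h^{C_2\sigma}\|\Pi_{4\sigma}\cR_yg\|+h^{-2\varepsilon}\sum_{\bullet=u,s}\|\Pi_{4\sigma}\cR_y(g-g^\bullet)\|+h^{10}.
\]
If $y$ is heavy, a multiple $f$ of $\Pi_{3\sigma}\cR_yg$ satisfies (H1)--(H3), with $C_0=C_2+10$, $a=r\,\mathrm{Id}$, $q=(0,y)$ and $\tilde r=h/r$. Indeed, (H1) and (H3) follow from the definition. For (H2), we replace $g$ by $g^u$ or $g^s$ and use (W1). The unstable leaves were just discussed. The stable leaves have slope $O(h^{\alpha_0/8})$ in the region considered, so they move by $o(h^{3\sigma}r)$ over $|\xi|\le h^{1/2-4\sigma}$. Nonstationary phase gives (H2), even with neighbourhoods of size $h^{5\sigma/2}$. When $\mu=0$ we may use $\cR_0$ and $q=p$ instead, since this shifts the frequencies by only $O(h^{-3\eta})$.

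\begin{lem}\label{heavy}
For $\rho$ outside a negligible set, every admissible $(p,\mu)$ with $|p-\rho|\le h^{1/2-2\eta}$ has a heavy $y$.
\end{lem}

\begin{proof}
Fix $\mu$, and let $S_p(R)=\{|x|\le Rr,\ |\xi|\le Rh^{1/2}\}$ in the chart at $p$. Take a maximal $h^{1-3\eta}/r$-separated family $(y_i)$ among the points $y$ above, and put $P_i=\cR_{y_i}^{-1}\Pi_{3\eta}\cR_{y_i}$. Split the indices into boundedly many classes, in each of which the $P_i$ are orthogonal modulo $O(h^\infty)$. Let $P^{(1)},P^{(2)},\dots$ be the sums over the classes.

Cut $g^u$ off to $|x|\le h^{-3\eta}r$. The product of the $1-P^{(l)}$ annihilates, modulo $O(h^\infty)$, each of its Lagrangian states with $|y|\le h^{1/2-3\eta}$. The other states stay away from $S_p(Ch^{-2\eta})$. Expanding the product gives
\[
\int_{S_p(Ch^{-2\eta})}|\mathcal Tg^u|^2\lesssim\sum_i\|\Pi_{4\eta}\cR_{y_i}g^u\|^2+O(h^\infty).
\]
Almost orthogonality also gives, for $\|v\|\lesssim1$,
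\[
\sum_i\|\Pi_{4\sigma}\cR_{y_i}v\|^2\lesssim h^{-C\sigma}\int_{S_p(h^{-5\sigma})}|\mathcal Tv|^2+O(h^\infty).
\]
So if $(p,\mu)$ has no heavy $y$, then
\[
\int_{S_p(Ch^{-2\eta})}|\mathcal Tg|^2\lesssim h^{-C\sigma}\int_{S_p(h^{-5\sigma})}\Big(h^{2C_2\sigma}|\mathcal Tg|^2+h^{-4\varepsilon}\sum_\bullet|\mathcal T(g-g^\bullet)|^2\Big)+h^{15}.
\]
Among these $p$, choose a maximal family with disjoint sets $S_p(1)$. By Lemma \ref{flat}, if two sets $S_p(R)$ with $R\le h^{-5\sigma}$ meet, each lies in a fixed dilate of the other. Hence the chosen $S_p(Ch^{-2\eta})$ cover all the exceptional $\rho$. By comparing volumes, the chosen $S_p(h^{-5\sigma})$ overlap at most $h^{-C\sigma}$ times. These exponents $C$ are absolute, so it remains to sum.
\end{proof}

Let $\mathcal G_0$ be the set of points within $h^{1/2-\eta}$ of $K$ that satisfy Lemma \ref{heavy} and its mirror. Let $\mathcal G_{i+1}$ be the set of $\rho\in\mathcal G_0$ such that, for every $|m|\le CL$, $\kappa^m$ maps some point within $h^{1/2-\eta}$ of $\rho$ to within $h^{1/2-\eta}$ of $\mathcal G_i$. By (W2) and the almost invariance of $g$,
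\[
\|\mathcal Tg\|_{L^2(\mathcal G_0\setminus\mathcal G_{i+1})}\lesssim L\big(\|\mathcal Tg\|_{L^2(\mathcal G_i^c)}+h^{4\varepsilon}\big).
\]
So for each fixed $i$ the complement of $\mathcal G_i$ is negligible, and $\mathcal G_i\ne\emptyset$.

\subsection{Loops are short}
Let $p\in K$ be within $h^{1/2-2\eta}$ of $\mathcal G_0$. By Proposition \ref{up}, $(X_p,h^{1/2})$ and $(Y_p,h^{1/2})$ have axes $V=V(p)$ and $W$, with $|V\cdot W|\le h^\gamma$. Let $n^+>0$ and $n^-<0$ be the first times, in each direction, at which
\[
|A_nV|^2\le h^\eta J_n.
\]
For $n^-\le n\le n^+$ with $|n|\le CL$, \eqref{tri} gives $\|A_n\|\lesssim Lh^{-\eta}|A_nV|$. Hence, for these $n$,
\begin{equation}\label{stable}
|A_nV'|\sim|A_nV|\qquad\text{for all unit vectors }V'=\pm V+O(h^{\gamma/3}).
\end{equation}
Note that $|A_n^{-T}W|=|A_nW^\perp|/J_n$. So Lemma \ref{weak} and its mirror show that $n^\pm$ are finite, and that $\ell^\pm(p):=|\log J_{n^\pm}|/L\le1$. At the times $n^\pm$ we have $\|A_n\|\lesssim Lh^{-\eta/2}J_n^{1/2}$. Thus $p$ has a forward loop of length $\ell^+$ and a backward loop of length $\ell^-$.

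\begin{lem}\label{short}
We have $\ell^++\ell^-<1$. If $\ell^-\le\ell^+$, then for all $\mu\in\eta\mathbb N$ with $\mu\le\ell^-$, the pair $(X_p,r_\mu)$ has an axis $V+O(h^{\gamma/2})$.
\end{lem}

\begin{proof}
By symmetry, assume $\ell^-\le\ell^+$. Let $0<\mu\le\min(\ell^-,1-\ell^-)$ be a multiple of $\eta$, and take the function $f$ given by a heavy $y$. Proposition \ref{up} applies to $f$ both with $r=r_\mu$ and with $r=r_{\mu-\eta}$, for the same $q$ and $\tilde r$. The two axes are almost orthogonal to the same vector, so they agree up to $O(h^{\gamma-C\eta})$. By induction, the axis at scale $r_\mu$ is $V+O(h^{\gamma/2})$.

By Lemma \ref{weak} and \eqref{stable}, $\ell^+\le1-\mu-\delta_0$; this also holds for $\mu=0$. Taking the largest $\mu$, and using $\eta<\delta_0$, we get $\ell^+<\max(1-\ell^-,\ell^-)$. Since $\ell^+\ge\ell^-$, this means $\ell^++\ell^-<1$. In particular $\min(\ell^-,1-\ell^-)=\ell^-$.
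\end{proof}

\subsection{Loops grow}
\begin{lem}\label{grow}
If $p\in K$ is within $O(h^{1/2-\eta})$ of $\mathcal G_{i+1}$, there is $p_1\in K$ within $O(h^{1/2-\eta})$ of $\mathcal G_i$ such that
\[
\ell^+(p_1)+\ell^-(p_1)\ge\ell^+(p)+\ell^-(p)+c\eta.
\]
\end{lem}

\begin{proof}
By symmetry, assume $\ell^-\le\ell^+$, so that $\ell^-<1/2$. Put $m=n^-$. There is a point within $O(h^{1/2-\eta})$ of $p$ whose image by $\kappa^m$ is within $h^{1/2-\eta}$ of some $\rho'\in\mathcal G_i$. By \eqref{2d} and \eqref{sum}, its orbit stays in the charts along $p$, and its $x$ coordinate contracts. Let $p_1$ be the intersection of the stable leaf of $\kappa^mp$ with the unstable leaf of a point of $K$ nearest to $\rho'$. Then $|p_1-\rho'|\lesssim h^{1/2-\eta}$. As the generating function of $\kappa^{|m|}$ has bounded derivatives, $\kappa^{|m|}p_1=(0,y)$ with $|y|\lesssim h^{1/2-\eta}$.

We compare the linearizations along the two orbits. Along the orbit $(0,\xi_j)$ of $(0,y)$, use the charts obtained by shearing those of $p$. Let $w_j=\max(\|A_j\|,\|A_j^{-1}\|)$. After conjugation by $A_j$, the error made at step $j$ is $O(|\xi_j|w_j\Lambda^{-|j|})$. For $0\le j\le n^+$, we have $|\xi_j|\lesssim|y|$ and $w_j\le h^{-1/2-\eta}$. For $m\le j\le0$, we have $|\xi_j|\lesssim w_j|y|$ by induction, and $w_j\le h^{-1/4-\eta}$. By \eqref{sum},
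\begin{equation}\label{compare}
A_j(0,y)=A_j(p)(1+O(h^c)),\qquad m\le j\le n^+.
\end{equation}
This computation allows $|y|\le h^{1/2-4\sigma}$. Its mirror shows that $\kappa^{|m|}$ is linear, up to a relative error $O(h^c)$, on the disc of radius $h^{1/2-4\sigma}$ in the unstable leaf of $p_1$. The stable leaves then carry the image to the unstable leaf of $p$, with a relative error $O(h^c)$, by H\"older continuity.

Let $f$ be the local model at $(p_1,0)$. By what precedes, it also satisfies (H2) with
\[
\mathsf X=a^{-1}X_p,\qquad a=h^{1/2}A_{|m|}(p_1).
\]
The singular values of $a$ are within a factor $h^{-2\eta}$ of $r_\mu$, where $\mu=\eta\lfloor\ell^-/\eta\rfloor$. Apply Proposition \ref{up} to both descriptions of $f$, with the same $\mathsf Y$. By Lemma \ref{short}, the direction of $A_{|m|}(p_1)V(p_1)$ is $\pm V+O(h^{\gamma/3})$. Now \eqref{stable} and \eqref{compare} give, for $m\le n\le n^+$,
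\[
\frac{|A_{n-m}(p_1)V(p_1)|^2}{J_{n-m}(p_1)}\sim\frac{|A_nV|^2/J_n}{|A_mV|^2/J_m}\gtrsim1.
\]
At least $c\eta L$ further steps are needed for the left side to fall below $h^\eta$. So $\ell^+(p_1)\ge\ell^-+\ell^++c\eta$.
\end{proof}

\subsection*{Conclusion}
Start from $\mathcal G_i$ with $i>1/(c\eta)$, and apply Lemma \ref{grow} $i$ times. This contradicts Lemma \ref{short} and proves Proposition \ref{res}.

Let $v_\lambda=\frac{dE}{d\lambda}u_0$, where $dE$ is the spectral measure of $\sqrt{-\Delta_D}$, and let $\cN(\lambda)=\|v_\lambda\|_{L^2(\mathcal C)}$. For any smooth obstacle and large $R_0$, Cardoso and Vodev \cite{CV} proved $\|1_{\mathcal C}(-\Delta_D-\lambda^2\pm i0)^{-1}1_{\mathcal C}\|\lesssim\lambda^{-1}$ for large $\lambda$. By Stone's formula and the positivity of $dE$,
\begin{equation}\label{far}
\int_1^\infty\cN(\lambda)^2\,d\lambda\lesssim\|u_0\|_{L^2}^2.
\end{equation}
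Propositions \ref{red} and \ref{res}, with $h=1/\lambda$, give
\begin{equation}\label{near}
\|g_\lambda\|+\|v_\lambda\|_{L^2(\mathcal B)}\lesssim\lambda^\varepsilon\cN(\lambda).
\end{equation}
The cutoff Dirichlet resolvent in $\R^3$ is holomorphic near the real axis, including $0$. Hence, for bounded $\lambda$,
\begin{equation}\label{low}
\|v_\lambda\|_{H^2(\mathcal B)}^2\lesssim\lambda^2\big\langle\tfrac{dE}{d\lambda}u_0,u_0\big\rangle.
\end{equation}
Since $e^{-it\Delta_D}u_0=\int e^{it\lambda^2}v_\lambda\,d\lambda$, Theorem \ref{smooth} follows from elliptic regularity and Plancherel's theorem.

\section{Proof of the main result}

We treat the Schr\"odinger equation, with $2<q<\infty$. Let $I=[1/(2h),2/h]$ and $H=L^2(I,\bigoplus L^2(P_a))$. The operators $M$ and $\cW_a$ act for each $\lambda\in I$ with parameter $1/\lambda$. Fix a class $a$, and put
\[
\cU G=\chi_au_G,\qquad u_G(t)=\int_Ie^{it\lambda^2}\cW_aG_\lambda\,d\lambda.
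\]
The function $u_G$ is a free solution, with $\|u_G(0)\|_{L^2}\lesssim\|G\|_H$. So $\cU:H\to L^qL^r$ is bounded.

\subsection{Reduction to wave packets}
Let $O$ be a small neighbourhood of $\supp\chi_a$. A \emph{packet} of aperture $\theta\in[h^{1/2},1]$ and focus $z\in O$ is an element $\phi\in H$, carried by $P_a$, such that
\[
\mathcal F_{1/\lambda}\phi_\lambda(\zeta)=c(\lambda)\,\theta^{-1}\alpha_\lambda\Big(\frac{\zeta-\zeta_0}\theta\Big)\tilde\chi(\zeta)e^{-i\lambda z\cdot(\zeta,\sqrt{1-|\zeta|^2})},
\]
where $\|c\|_{L^2(I)}\le1$ and $\alpha_\lambda$ lies in a fixed bounded subset of $C_c^\infty$. When $\theta=h^{1/2}$, we also allow any $z\in P_a$. The next lemma is a local form of the refined Strichartz inequalities of \cite{BV,Ram}.

\begin{lem}\label{refined}
For some $\vartheta>0$, $\|\cU G\|_{L^qL^r}\lesssim\|G\|^{1-\vartheta}\sup_\phi|\langle G,\phi\rangle|^\vartheta$.
\end{lem}

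\begin{proof}
By H\"older's inequality and the free estimates, it is enough to treat $q=r=p=10/3$. Rescale $u=u_G$ to frequency one, and let $f$ be the Fourier transform of its data. Use a smooth Whitney decomposition, stopped at the scale $h^{1/2}$, and separate variables by Fourier series. This reduces $u^2$ to sums $\sum_\theta\sum_{\tau\sim\tau'}u_\tau u_{\tau'}$. Here $u_\tau$ is a smooth localization to a cube $\tau$ of dyadic side $\theta$. The cubes $\tau,\tau'$ are at distance $\sim\theta$, or $\lesssim\theta$ at the last scale.

The space-time spectra of the products lie in parallelepipeds that have bounded overlap, even after dilation and thickening by $c\theta^2$. So the products are almost orthogonal in $L^{p/2}$ \cite[Lemma 6.1]{TVV}. Truncating $\chi_a(hx)^2$ to frequencies $c\theta^2$ makes an error $O((h/\theta^2)^{100}\langle hx\rangle^{-100})$. We estimate this error one scale at a time, using a majorant with frequencies $O(h)$. Therefore
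\[
\|\chi_a(hx)u\|_p^p\lesssim\sum_\theta\sum_{\tau\sim\tau'}\|w_\theta u_\tau u_{\tau'}\|_{p/2}^{p/2},\qquad w_\theta=1_O(hx)+(h/\theta^2)^{50}\langle hx\rangle^{-100}.
\]

Tao's bilinear estimate \cite{Tao} bounds, in $L^{p_1/2}(\R^{1+3})$ for every $p_1>3$, the product of two $L^2$ solutions with separated unit frequencies. Rescale it, and interpolate with the trivial $L^\infty$ bound. For some $s_0<2$ and $3<p_0<p$, this gives
\[
\|w_\theta u_\tau u_{\tau'}\|_{p_0/2}\lesssim|\tau|^{1-p/p_0}c_\tau c_{\tau'},\qquad c_\tau=|\tau|^{1/2-1/s_0}\|f\|_{L^{s_0}(\tau)}.
\]
At the last scale we interpolate instead with $\|w_\theta u_\tau u_{\tau'}\|_1\lesssim h^{-1}\|f\|_{L^2(\tau)}\|f\|_{L^2(\tau')}$, which is free local smoothing. Since $s_0<2<p_0$, we have $\sum_\tau c_\tau^{p_0}\lesssim\|f\|_2^{p_0}$, the sum being over all dyadic cubes \cite[Theorem 1.3]{BV}. Hence
\[
\|\chi_a(hx)u\|_p^p\lesssim\|f\|_2^{p_0}\Big(\sup_\tau|\tau|^{-1/2}\|w_\theta^{1/2}u_\tau\|_\infty\Big)^{p-p_0}.
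\]
If $hx\in O$, then $|\tau|^{-1/2}u_\tau(t,x)$ is the pairing of $G$ with a packet. Otherwise, split the amplitude into pieces of aperture $h^{1/2}$, and expand each in a Fourier series. This gives packets with foci in $P_a$, of total weight $O(\theta^2h^{-1}\langle hx\rangle^{10})$. The factor $w_\theta^{1/2}$ absorbs this weight.
\end{proof}

\subsection{Decay of wave packets}
\begin{lem}\label{packets}
There are $c,C>0$ such that all packets satisfy
\[
|\langle M^n\phi,\phi'\rangle|\lesssim e^{-cn}\quad(n\le cL),\qquad\|M^n\phi\|+\|M^{*n}\phi\|\lesssim h^c\quad(n\ge CL).
\]
\end{lem}

\begin{proof}
We may fix $\lambda$ and drop $c(\lambda)$. Writing $\alpha_\lambda$ as a Fourier integral expresses $\phi$ as a superposition, of weight $O(\theta^{-1})$, of packets of aperture one with foci close to $z$. By \eqref{transv} and Lemma \ref{wkb}, $M_w$ maps each of them to a Lagrangian state of amplitude $O(e^{-cn})$. For large $n$ its Lagrangian is close to an unstable leaf. By \eqref{transv} again and stationary phase,
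\[
|\langle M_w\phi,\phi'\rangle|\lesssim e^{-cn}h/(\theta\theta')\le e^{-cn}.
\]
Let $n\le cL$. If $\min(\theta,\theta')\le h^{1/4}$, at most one itinerary contributes. Otherwise $h/(\theta\theta')\le h^{1/2}$ absorbs the number of itineraries. This proves the first bound.

For the second, let $\Sigma$ be the Lagrangian of $\phi$, and let $X$ be its intersection with the stable leaves. Fix $\delta<\alpha_0/20$. We claim that the $\theta h^\delta$-neighbourhood of $X$ fills a proportion $O(h^c)$ of any disc of radius $\theta$ in $\Sigma$.

Define escape times on $\Sigma$ as in Section 3, with $\nu\gg1/\delta$. For $x\in X$, consider the discs centred at $x$ whose radii $k_0^{-j}$ lie between $\theta h^\delta$ and $\theta h^{\delta/2}$. Their escape times are $O(L)$. So for half of them, the next disc escapes at most $C\delta^{-1}\log k_0$ steps later. As in Lemma \ref{select}, the final map of such a disc has a jet bounded below, so its image has diameter $\gtrsim1$. This image contains a point at distance $\gtrsim1$ from the totally disconnected set $K$, whereas the image of $X$ is within $o(1)$ of $K$. Hence the disc contains a disc of comparable radius that misses $X$.

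Thus $X$ is mean porous, and the claim follows as in \cite{KR}. Explicitly, the sets $\{\operatorname{dist}(\cdot,X)\sim k_0^{-j}\}$ have bounded overlap. So the sum of their averages at the scales $k_0^{-j}$ is exponentially integrable, by the John--Nirenberg inequality. This sum is $\gtrsim L$ on the neighbourhood in question.

Now choose symplectic coordinates in which $\Sigma=\{\xi=0\}$ and the stable leaf nearest to the packet is $\{x=0\}$. The packet becomes $\theta^{-1}\alpha((x-x_0)/\theta)$, with $\alpha$ bounded in $\mathcal S$. If $|x_0|>\theta h^{-2\delta}$, we conclude by (W1). Otherwise, cut off smoothly the part within $\theta h^\delta$ of $X$. By the claim, it has norm $O(h^c)$. The rest is microlocalized in $|x|\lesssim\theta h^{-2\delta}$, $|\xi|\le h^{1-2\delta}/\theta$. There the stable leaves move by $O(h^{1-4\delta}\theta^{\alpha_0-1})=o(\theta h^\delta)$. By (W1) and nonstationary phase, $M^n$ annihilates the rest modulo $O(h^\infty)$. The bound for $M^*$ is the mirror statement.
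\end{proof}

Applying Lemma \ref{refined} twice for the first bound, and once for the second, we get
\begin{equation}\label{decay}
\|\cU M^n\cU^*\|\lesssim e^{-cn}\quad(n\le cL),\qquad\|\cU M^n\|\lesssim h^{2c_2}\quad(n\ge CL),
\end{equation}
for some $c_2>0$.

\subsection{The trapped part}
Let $u_0$ have spectral support in $I$ and norm $1$, and let $g,k\in H$ be given by Proposition \ref{red}. By \eqref{far} and \eqref{near}, $\|k_1\|+\|k_2\|\lesssim1$ and $\|g\|\lesssim h^{-\varepsilon}$.

\begin{prop}\label{trapped}
We have $\|\cU g\|_{L^qL^r}\lesssim1$.
\end{prop}

\begin{proof}
Let $\psi=\cU^*F$ with $\|F\|_{L^{q'}L^{r'}}\le1$. Since $M$ is a contraction, the numbers $b_n=\langle M^n\psi,\psi\rangle$ and $b_{-n}=\overline{b_n}$ are the Fourier coefficients of a positive measure on the circle. Testing it against Fej\'er kernels and using \eqref{decay}, we see that arcs of length $1/L$ have mass $O(1/L)$. So $\sum\chi(n/L)b_n=O(1)$ for every fixed $\chi\in C_c^\infty(\R)$. Put $\varrho=1-h^{c_2}$. With the second bound in \eqref{decay}, we obtain $\sum_n\varrho^{|n|}b_n\lesssim1$.

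Let $w=(1-\varrho M^*)^{-1}\psi$. Then
\[
\|w\|^2-\varrho^2\|M^*w\|^2=2\operatorname{Re}\langle w,\psi\rangle-\|\psi\|^2=\sum_{n\in\mathbb Z}\varrho^{|n|}b_n\lesssim1.
\]
It follows that $\|w\|\lesssim h^{-c_2/2}$ and $\|w-MM^*w\|\lesssim1$. Also $w-M^*w=\psi-h^{c_2}M^*w=O(1)$, and therefore $w-Mw=O(1)$. By Proposition \ref{red},
\begin{align*}
\langle g,\psi\rangle&=\langle k,w\rangle+h^{c_2}\langle Mg,w\rangle\\
&=\langle k_1,w-M^{*n_*}w\rangle+\langle k_2,w-M^{n_*}w\rangle+O(h^{c_2/2-\varepsilon}).
\end{align*}
This is bounded if $\varepsilon<c_2/2$.
\end{proof}

\subsection*{Conclusion}
Write $u=u^\sharp+u^\flat$ according to Proposition \ref{red}, absorbing the $O(h^\infty)$ errors in $u^\sharp$. Proposition \ref{trapped} and the free estimate for $u_k$ bound $u^\sharp$ in $L^qL^r$.

Choose cutoffs $\beta_i$ supported in $\{|x|<2R_0\}$, equal to $1$ near $\Theta_i$ and to $0$ near the other obstacles, such that $\beta=\sum\beta_i=1$ near $\{|x|\le R_0\}$. By Proposition \ref{red} and elliptic regularity, $(\Delta+\lambda^2)\beta_iv_\lambda^\flat$ is $O(\lambda\cN)$ in $L^2$ and $O(\cN)$ in $H^{-1}$. So $\beta_iu^\flat$ belongs to $L^2L^2$ and solves the equation outside the single obstacle $\Theta_i$, with a compactly supported source that is bounded in $L^2H^{-1/2}$. Outside $\Theta_i$, the global non-endpoint Strichartz estimates hold \cite{Iva}, and so does smoothing without loss \cite{BGT}. Since $q>2$, the Christ--Kiselev lemma \cite{CK} bounds $\beta_iu^\flat$ in $L^qL^r$. The same argument in $\R^3$ applies to $(1-\beta)u$, whose source is supported in $\mathcal C$.

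This proves the estimate for each large dyadic frequency. We sum by the Littlewood--Paley inequality for $\Delta_D$ \cite{IP}, as $q,r\ge2$. For the part of $u$ with bounded frequencies, \eqref{low} gives a bound in $H^1(\R,H^2(\mathcal B))$. This controls $\beta u$ and the source of $(1-\beta)u$. Theorem \ref{main} is proved for the Schr\"odinger equation.

\section{The wave equation}

By the Sobolev inequalities for $\Delta_D$, it is enough to consider $1/q+1/r=1/2$ with $2<q<\infty$. Then $s=2/q\in(0,1)$. We may take $u=\int e^{it\lambda}v_\lambda\,d\lambda$. Sections 2--5 concern the Helmholtz equation, so they apply as they stand.

In Section 6, replace $e^{it\lambda^2}$ by $e^{it\lambda}$ and multiply $\cU$ by $h^s$. In the proof of Lemma \ref{refined}, take $p=4$, and let $\tau$ run over the sectors of aperture $\theta$, so that $|\tau|\sim\theta^2$. The spectrum of $u_\tau u_{\tau'}$ lies in a sector of aperture $O(\theta)$, at distance $\sim\theta^2$ from the cone ($\lesssim\theta^2$ at the last scale). Orthogonality is then Plancherel's theorem. Wolff's bilinear estimate for the cone \cite{Wol} has the same range $p_1>3$ as Tao's, and Lorentz rescaling gives the same factor $|\tau|^{1-p/p_0}$. The bound on $\sum c_\tau^{p_0}$ follows by applying \cite{BV} on the sphere to the radial $L^2$ norm of $f$. The packets are the same. So Proposition \ref{trapped} holds, and it bounds $u^\sharp$.

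The pair $(\beta_iu^\flat,\beta_i\partial_tu^\flat)$ is bounded by $\|u_0\|_{\dot H^s}$ in $L^2(\R,H^s\times H^{s-1})$, and so is its source in $L^2H^{s-1}$. We apply the local Strichartz estimates outside one strictly convex obstacle \cite{SS95} on unit time intervals, and sum using $q\ge2$.

The function $(1-\beta)u$ solves the free equation with a compactly supported source in $L^2H^{s-1}$. Its data are bounded in $\dot H^s\times\dot H^{s-1}(\R^3)$, by Hardy's inequality, interpolation and duality. The free estimate $\|\chi e^{it|D|}f\|_{L^2H^{1-s}}\lesssim\|f\|_{\dot H^{1-s}}$ of \cite[Lemma 2.2]{SS00} and the Christ--Kiselev lemma give the required bound. Bounded frequencies are handled by \eqref{low}, since $s\le1$. The Littlewood--Paley inequality completes the proof of Theorem \ref{main}.

\begin{thebibliography}{HSTZ25}

\bibitem[BV07]{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007).

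\bibitem[BD18]{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018).

\bibitem[Bur04]{Bur} N. Burq, \emph{Smoothing effect for Schr\"odinger boundary value problems}, Duke Math. J. \textbf{123} (2004).

\bibitem[BGT04]{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{On nonlinear Schr\"odinger equations in exterior domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004).

\bibitem[BGH10]{BGH} N. Burq, C. Guillarmou and A. Hassell, \emph{Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[CV02]{CV} F. Cardoso and G. Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds. II}, Ann. Henri Poincar\'e \textbf{3} (2002).

\bibitem[CK01]{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001).

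\bibitem[Coh22]{Coh1} A. Cohen, \emph{Fractal uncertainty for discrete 2D Cantor sets}, arXiv:2206.14131.

\bibitem[Coh25]{Coh2} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. \textbf{202} (2025).

\bibitem[DSW21]{DSW} B. Delarue, P. Sch\"utte and T. Weich, \emph{Resonances and weighted zeta functions for obstacle scattering via smooth models}, arXiv:2109.05907.

\bibitem[Fur02]{Fur} J.-P. Furter, \emph{On the length of polynomial automorphisms of the affine plane}, Math. Ann. \textbf{322} (2002).

\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I, II}, Springer, 1983.

\bibitem[HSTZ25]{HSTZ} X. Huang, C. D. Sogge, Z. Tao and Z. Zhang, \emph{Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.

\bibitem[Ika88]{Ika} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier \textbf{38} (1988).

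\bibitem[Iva10]{Iva} O. Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles}, Anal. PDE \textbf{3} (2010).

\bibitem[IP17]{IP} O. Ivanovici and F. Planchon, \emph{Square function and heat flow estimates on domains}, Comm. Partial Differential Equations \textbf{42} (2017).

\bibitem[JZZ26]{JZZ} L. Jin, A. Zhang and H. Zhang, \emph{Anisotropic 2D FUP and quantum open baker's map}, arXiv:2606.23160.

\bibitem[KT98]{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Koo88]{Koo} P. Koosis, \emph{The logarithmic integral I}, Cambridge University Press, 1988.

\bibitem[KR97]{KR} P. Koskela and S. Rohde, \emph{Hausdorff dimension and mean porosity}, Math. Ann. \textbf{309} (1997).

\bibitem[Laf17a]{Laf1} D. Lafontaine, \emph{Strichartz estimates without loss outside two strictly convex obstacles}, arXiv:1709.03836.

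\bibitem[Laf17b]{Laf2} D. Lafontaine, \emph{About the wave equation outside two strictly convex obstacles}, arXiv:1711.09734.

\bibitem[Laf18]{Laf} D. Lafontaine, \emph{Strichartz estimates without loss outside many strictly convex obstacles}, arXiv:1811.12357.

\bibitem[MS78]{MS} R. Melrose and J. Sj\"ostrand, \emph{Singularities of boundary value problems. I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\bibitem[NSZ14]{NSZ} S. Nonnenmacher, J. Sj\"ostrand and M. Zworski, \emph{Fractal Weyl law for open quantum chaotic maps}, Ann. of Math. \textbf{179} (2014).

\bibitem[NZ09]{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. \textbf{203} (2009).

\bibitem[Ram12]{Ram} J. Ramos, \emph{A refinement of the Strichartz inequality for the wave equation with applications}, Adv. Math. \textbf{230} (2012).

\bibitem[SS95]{SS95} H. F. Smith and C. D. Sogge, \emph{On the critical semilinear wave equation outside convex obstacles}, J. Amer. Math. Soc. \textbf{8} (1995).

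\bibitem[SS00]{SS00} H. F. Smith and C. D. Sogge, \emph{Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm. Partial Differential Equations \textbf{25} (2000).

\bibitem[Tao03]{Tao} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem[TVV98]{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998).

\bibitem[Vac22]{Vac} L. Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, arXiv:2201.08259.

\bibitem[Wol01]{Wol} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. \textbf{153} (2001).

\bibitem[Yom87]{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987).

\end{thebibliography}
\end{document}
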